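\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\title{The Ising model on dynamical triangulations:\\ polynomial mixing at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Metropolis chain of edge flips and single-spin updates for the Ising model on triangulations of the sphere mixes in time polynomial in the number of vertices. This holds for every fixed coupling, ferromagnetic or antiferromagnetic, and every external field. It remains true with an arbitrary positive weight per interface, which covers the loop $O(q)$ model. The proof encodes spin configurations by nested blossoming trees, and shows that these trees can be pruned with polynomial congestion. The order of pruning is given by a variant of the Horton--Strahler number in which branchings are counted in expectation. No information about the phase diagram is used.
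\end{abstract}

\tableofcontents

\section{Introduction}

We study the Monte Carlo dynamics of an Ising model whose underlying triangulation evolves together with the spins. Models of this kind go back to Kazakov \cite{Ka}, and describe matter coupled to two-dimensional quantum gravity. They are simulated by alternating spin updates with flips of edges, and the resulting autocorrelation times have been measured numerically \cite{BFHM}.

Our main result is that this dynamics mixes in polynomial time for all values of the parameters. On a fixed lattice the situation is different. In a square box with $n$ sites and free boundary, Glauber dynamics is polynomial at the critical point \cite{LS}, but needs time $e^{c\sqrt n}$ at low temperature \cite{Th}. A moving triangulation can pass from one phase to the other by growing a new region behind a neck of bounded length. The difficulty is to show that every set of configurations, however atypical, can be drained through such a neck at a polynomial rate.

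\subsection{Spins on triangulations and the flip dynamics}

Triangulations are allowed to have loops and multiple edges. They are \emph{rooted} if an oriented edge is distinguished. For $n\ge3$, let $\Omega_n$ be the set of pairs $X=(M,\sigma)$, where $M$ is a rooted triangulation of the sphere with $n$ vertices and $\sigma:V(M)\to\{\pm1\}$. A \emph{cluster} is a connected component of the graph formed by all vertices and the monochromatic edges. The duals of the bichromatic edges form disjoint simple cycles, called \emph{interfaces}. Fix $\beta,h\in\R$ and $q>0$, and let $\pi_n$ be the probability measure on $\Omega_n$ proportional to
\[
W(X)=q^{\#\text{interfaces}}\exp\Big(\beta\sum_{\{u,v\}\in E(M)}\sigma_u\sigma_v+h\sum_{v\in V(M)}\sigma_v\Big).
\]
For $q=1$ this is the Ising model. For $h=0$ the interfaces form the loop $O(q)$ model with weight $e^{-2\beta}$ per visited triangle.

To \emph{flip} an edge, erase it and draw the other diagonal of the resulting quadrangle. An edge with the same triangle on both sides is left unchanged. If the root is flipped, the new edge becomes the root and gets a uniform orientation. The \emph{flip dynamics} does nothing with probability $1/2$, proposes to flip a uniform edge with probability $1/4$, and proposes to change the spin of a uniform vertex with probability $1/4$. A proposal $X\to X'$ is accepted with probability $\min(1,W(X')/W(X))$. This chain is reversible with respect to $\pi_n$.

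\subsection{Polynomial mixing}

\begin{theorem}\label{thm:main}
For every $\beta,h\in\R$ and $q>0$ there is a constant $C$ such that, for all $n\ge3$, the inverse spectral gap and the total variation mixing time of the flip dynamics on $\Omega_n$ are at most $n^C$.
\end{theorem}

Let us compare this with earlier work, which concerns maps without spins. For the flip walk on uniform triangulations of the sphere, Budzinski \cite{Bu} proved a lower bound of order $n^{5/4}$ and conjectured a polynomial upper bound. This walk, slowed down by a constant factor, is the marginal of our chain when $\beta=h=0$ and $q=1$. So Theorem~\ref{thm:main} contains the conjectured bound as its non-interacting case. Polynomial bounds were proved for quadrangulations by Caraceni and Stauffer \cite{CS1}, and for general planar maps by Caraceni \cite{Ca}. Further cases, including simple triangulations, are announced in \cite{CS2}. For triangulations of a convex polygon see \cite{AFST} and the references there. We know of no earlier polynomial bound for the Ising flip dynamics with $\beta\neq0$.

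The papers \cite{CS1,Ca} construct canonical paths by shrinking one object while growing another, an idea also used in \cite{MS}. We follow this plan. In those papers it rests on exact couplings of uniform objects of consecutive sizes, in the spirit of \cite{LW}. No such coupling is available for $\pi_n$, whose large-scale behaviour depends on the parameters. For instance, when $h=0$ and $q=1$ the counting exponent is $7/3$ at the critical temperature and $5/2$ elsewhere \cite{BBM,AMS}. Our replacement is a pruning theorem for branching processes (Theorem~\ref{thm:prune}), which loses a polynomial factor in total and is insensitive to the phase. A polynomial bound of a related kind was obtained by a different method in \cite{CMRT}, for a critical kinetically constrained model on a regular tree.

\subsection{Further directions}

Our exponent depends on $(\beta,h,q)$, and we have not tried to optimize it. It would be interesting to know whether one exponent works for all parameters, and what the true exponent is at the critical temperature. The proof does not cover simple triangulations or Potts spins with three or more values.

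\subsection{Strategy and organization}

Section~\ref{sec:bij} encodes configurations by trees. Section~\ref{sec:prune} describes how to prune these trees, and how to reproduce the pruning by local moves on maps. Section~\ref{sec:mix} states the consequences for canonical paths and deduces Theorem~\ref{thm:main}. The remaining proofs are grouped in three parts: combinatorial (Section~\ref{sec:pf-comb}), probabilistic (Section~\ref{sec:pf-prob}), and the construction of the paths (Section~\ref{sec:pf-paths}).

Throughout, $c,C>0$ denote constants that depend only on $(\beta,h,q)$ and may change from line to line, and $N\ge2$. The word ``bounded'' and the symbol $O(\cdot)$ refer to universal constants.

\section{A bijection between spin configurations and nested trees}\label{sec:bij}

\subsection{Basic definitions: cubic maps, weights, and moves}

We work with dual maps and forget the root. From now on a \emph{configuration} is an unrooted connected cubic planar map $X$ whose faces have colours $\pm1$. Its \emph{size} $|X|$ is its number of vertices. Thus $\Omega_n$ corresponds to size $2n-4$, and clusters are sets of faces. In $W(X)$ the interaction term is a product over the vertices of $X$. A vertex contributes $b=e^{-\beta/2}$ if it lies on an interface, and $a=e^{3\beta/2}$ otherwise. Let $t_c\in(0,\infty)$ be the radius of convergence of $\sum_Xt^{|X|}W(X)$, and put
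\[
\nu(X)=t_c^{|X|}W(X),\qquad A_k=\sum_{|X|=k}\nu(X).
\]

A \emph{move} is one of the following.
\begin{itemize}
\item A \emph{flip}: contract a non-loop edge and expand it in the other direction.
\item An \emph{insertion}: create two vertices on the boundary of a face and join them by an edge inside it. Both new faces keep the old colour. The inverse operation is an \emph{erasure}.
\item A \emph{recolouring} of a face of bounded degree.
\end{itemize}
The degree bound is a universal constant, which will be increased twice in Section~\ref{sec:pf-flow}. A move changes the size by at most $2$ and changes $\nu$ by a factor in $[c,C]$. There are $N^{O(1)}$ configurations within $O(1)$ moves of a given configuration of size $O(N)$. We use these facts without further mention.

Suppose that a vertex has been created on the boundary of a face, with its third half-edge pointing into that face. Moving it past the next vertex of the boundary is a single flip. We call this \emph{sliding}.

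A \emph{lollipop} is a loop together with the third edge at its vertex, which we call its \emph{stick}. A \emph{blob} is a connected part of a configuration which lies in a disc containing nothing else, and is attached to the rest by one or two edges. In the second case we require the faces along these two edges to have the same colour.

\begin{lemma}\label{lem:local}
Each of the following takes $O(1)$ moves. In (i)--(iii), none of these moves increases the size.
\begin{itemize}
\item[(i)] Removing a lollipop from a configuration of size at least $4$.
\item[(ii)] Reducing by $2$ the size of a configuration of size at least $4$.
\item[(iii)] Replacing a blob of bounded size by a lollipop with a prescribed inner colour (one attaching edge), or by a plain edge (two attaching edges).
\item[(iv)] Cutting two edges of a common face and rejoining their ends across that face, provided that the result is connected and all faces incident to the two edges have the same colour.
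\end{itemize}
\end{lemma}

\subsection{The bijection}

We cut a configuration along its interfaces, as in the gasket decomposition \cite{BBG,AM}, and encode each cluster by a blossoming tree of Bouttier, Di Francesco and Guitter \cite{BDG}. What remains of the cubic map follows the interfaces, and is dual to a spanning tree in each cluster. A structure with these two properties is used in \cite{BHS} to encode percolated triangulations.

\begin{definition}
Let $s\in\{\pm1\}$ and $\delta\in\{0,1\}$. A finite \emph{tree of sort} $(s,\delta)$ is either a \emph{leaf}, which is allowed only if $\delta=1$, or a \emph{node} carrying a word of letters. A letter is either a \emph{bud}, which has a colour and has charge $-1$, or a tree of some sort $(s',\delta')$, which has colour $s'$ and charge $\delta'$. There are two kinds of nodes:
\begin{itemize}
\item a \emph{fork} has two letters, both of colour $s$;
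\item a \emph{ring} has any number $m\ge0$ of letters, of either colour.
\end{itemize}
The charges of the letters of colour $s$ sum to $\delta$, and those of colour $-s$ sum to $0$. The letters which are trees are the \emph{children} of the node. The leaf and the empty ring are called \emph{trivial}, so each sort has exactly one trivial tree.
\end{definition}

We draw a tree hanging from a \emph{parent edge}. A bud or a leaf is a dangling half-edge, called a \emph{stem}. A fork is a cubic vertex. A ring with $m$ letters is a circle through $m+1$ vertices. The parent edge reaches one of them from outside. The letters are attached to the others in clockwise order, outside the circle if they have colour $s$ and inside otherwise. The \emph{size} $|\tau|$ is the number of vertices drawn. A tree has at most $2|\tau|$ letters in total.

If $\tau$ has sort $(s,0)$, we end its parent edge with a loop, called the \emph{handle}. The circles and the handle cut the sphere into \emph{regions}. We colour them alternately, the \emph{top region} (which contains the parent edge) having colour $s$. In each region the complement of the drawing is a disc, and there are as many leaves as buds. Go around this disc with the drawing on the left, and read leaves as opening parentheses and buds as closing ones. Join the stems which are matched in this cyclic word, and mark the face enclosed by no matched pair. We call the result the \emph{closure} $\Phi(\tau)$.

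A \emph{marked configuration} is a configuration with a distinguished loop which is an interface (the handle), and one marked face in each cluster other than the inside of the handle.

For $t>0$, let $w_t(\tau)$ be the product of the factors in Table~\ref{tab}, and write $w=w_{t_c}$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Tree & Configuration & Factor in $w_t$\\\hline
fork & vertex on no interface & $ta$\\
vertex of a ring & vertex on an interface & $tb$\\
leaf of colour $s$ & unmarked face & $e^{hs}$\\
ring of colour $s$ whose inner & interface, and marked face of & $qe^{-hs}/(\ell+1)$\\
region has $\ell$ leaves & a cluster of $\ell+1$ faces & \\\hline
\end{tabular}
\caption{The dictionary given by $\Phi$.}\label{tab}
\end{table}

\begin{theorem}\label{thm:bij}
The closure $\Phi$ is a bijection from trees of sorts $(\pm1,0)$ to marked configurations. If $X=\Phi(\tau)$, then $|X|=|\tau|+1$ and
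\begin{equation}\label{eq:weight}
t^{|X|}W(X)=tbq\;w_t(\tau)\prod_{\mathcal C}\#\mathcal C,
\end{equation}
where $\mathcal C$ ranges over the clusters other than the top region and the inside of the handle.
\end{theorem}

\begin{lemma}\label{lem:finite}
Let $\bar Z(s,\delta)$ be the total $w$-weight of the trees of sort $(s,\delta)$. Then
\begin{equation}\label{eq:rho}
t_cb\sum_{s=\pm1}\Big(2\sqrt{\bar Z(s,1)}+\bar Z(s,0)\Big)\le1 .
\end{equation}
In particular these weights are finite. Moreover $\sum_kA_k<\infty$.
\end{lemma}

Lemma~\ref{lem:local} and Theorem~\ref{thm:bij} are proved in Section~\ref{sec:pf-comb}, and Lemma~\ref{lem:finite} in Section~\ref{sec:pf-prob}.

\section{Pruning nested trees}\label{sec:prune}

\subsection{Operations on trees and the pruning theorem}

We use two \emph{operations}, neither of which increases the size.
\begin{itemize}
\item A \emph{deletion} removes a trivial child from a ring with more than three children. If this child is a leaf, a bud of the same colour is removed from the same ring.
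\item A \emph{collapse} takes a non-trivial subtree with at most three children, all trivial, and replaces it by the trivial tree of its sort.
\end{itemize}
A \emph{pruning} of $\tau$ is a sequence of operations leading from $\tau$ to a trivial tree. It has $O(|\tau|)$ steps, since each subtree is collapsed at most once and deleted at most once.

\begin{theorem}\label{thm:prune}
For each $N$ one can choose a random pruning of every tree $\tau$ of sort $(\pm1,0)$ and size at most $N$ so that, for every tree $U$,
\[
\sum_{|\tau|\le N}w(\tau)\,\P(\text{the pruning of $\tau$ visits }U)\le N^Cw(U).
\]
\end{theorem}

An operation can alter the closure along a long path, because it shifts a matching of parentheses. This resembles the cut-and-slide surgery of \cite{Bet}. The next statement allows us to perform the shift one move at a time.

\begin{proposition}\label{prop:emul}
To each operation $U\to U'$ on trees of sort $(\pm1,0)$ and size at most $N$, one can associate a path of $O(N)$ moves from $\Phi(U)$ to $\Phi(U')$, through configurations of size $|U|+O(1)$, with the following property. For each configuration $Y$ there is a set $\mathcal U(Y)$ of trees, of total $w$-weight at most $N^C\nu(Y)$, such that the path can visit $Y$ only if $U$ or $U'$ belongs to $\mathcal U(Y)$.
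\end{proposition}

In the rest of this section we fix $N$ and define the pruning of Theorem~\ref{thm:prune}.

\subsection{Labels and the branching property}

The factors $1/(\ell+1)$ prevent $w$ from being a product of local weights. We remove them by Gauss--Legendre quadrature \cite[\S3.5(v)]{DLMF}. There are $N$ points $u\in(0,1)$ and weights $\gamma(u)>0$ such that
\[
\sum_u\gamma(u)u^\ell\le\frac1{\ell+1}\quad\text{for all }\ell\ge0,\qquad\text{with equality for }\ell<2N .
\]
The inequality holds because the quadrature error is a positive multiple of a value of the derivative of order $2N$.

A \emph{labelled tree of type} $(s,\delta,u)$, where $u$ is a quadrature point or $1$, is a tree of sort $(s,\delta)$ in which each non-empty ring carries a quadrature point as a label. The region just inside a ring gets the label of that ring, and the top region gets the label $u$. Each subtree then has a type, formed by its sort and the label of its top region.

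The weight of a labelled tree is defined by Table~\ref{tab} with $t=t_ce^{-1/N}$ and two changes. A ring with label $u'$ has the factor $\gamma(u')$ in place of $1/(\ell+1)$. Each leaf has an extra factor equal to the label of its region. A tree of charge $1$ has a leaf in its top region, so the total weight of a type satisfies
\[
Z(s,\delta,u)\le u^\delta\bar Z(s,\delta).
\]
Normalizing gives a probability measure on each type. We denote all these measures by $\P$, the type being clear from the context.

The \emph{pattern} of a node consists of its kind, its label, and its word with each child replaced by its type. Given the pattern of the root, the children are independent and follow the laws of their types. The trivial tree has weight at least $cu^\delta$, and $ke^{-k/N}\le N$. Hence there is $\eta>0$, depending only on $(\beta,h,q)$, such that for all types
\begin{equation}\label{eq:basic}
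\P(\tau\text{ is trivial})\ge\eta,\qquad \E|\tau|\le CN .
\end{equation}
For the type $(s,0,1)$ and an unlabelled tree $U$ of size at most $N$, we have
\begin{equation}\label{eq:compare}
c\,w(U)\le\P(\tau\text{ without its labels is }U)\le C\,w(U).
\end{equation}

\subsection{Ranks}

The Horton--Strahler number (see \cite{FRV}) increases when two subtrees of equal order meet. Our rank increases when many such meetings are expected, whether or not they occur.

If $v$ is a descendant of $x$, the \emph{side subtrees} from $v$ to $x$ are the siblings of $v$ and the siblings of the nodes strictly between $v$ and $x$. Put $K=14$.

\begin{definition}
Let $E_0$ be the set of all labelled trees. Suppose that $E_0,\dots,E_{j-1}$ are defined. For $i<j$ and a subtree $y$, let $p_y(i)$ be the probability of $E_i$ under the law of the type of $y$. The \emph{$i$-exposure} from $v$ to $x$ is the sum of $p_y(i)$ over the side subtrees $y$ from $v$ to $x$. A tree belongs to $E_j$ if, for some $i<j$, it has a subtree $v\in E_i$ whose $i$-exposure to the root is at least $K^{j-i}$. The \emph{rank} of $\tau$ is $\rk(\tau)=\max\{j:\tau\in E_j\}$.
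\end{definition}

\begin{lemma}\label{lem:rank}
The sets $E_j$ decrease with $j$. The rank of a tree is at least that of each of its subtrees, and operations do not increase it. For every type, $\P(E_j)\le CN2^{-j}$. Every tree of size at most $N$ has rank at most $2\log_2N+C$.
\end{lemma}

\subsection{Thinning of rings and the pruning rule}

The children of a ring fall into four \emph{classes} according to their sorts. Children in the same class have the same type. A \emph{thinning} of a pattern $\omega_0$ is a sequence of patterns $\omega_0,\dots,\omega_L$, stopped as soon as there are at most three children. Each step removes one child, together with a bud of the same colour if the child has charge $1$. For a fork, $L=0$.

\begin{lemma}\label{lem:thin}
One can choose a random thinning of each pattern so that the following holds for every type, when $\omega_0$ is the root pattern of a tree of law $\P$. Let $\omega$ be a pattern with $m$ letters and more than three children, let $y$ be one of its children, let $i$ be a class, and let $M\ge1$. Then
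\begin{multline*}
\P(\text{the thinning visits $\omega$ and next removes $y$, and $\omega_0$ has at most $M$ children of class $i$})\\
\le C(1+M/m)^2\,\P(\omega_0=\omega).
\end{multline*}
\end{lemma}

For a pattern $\omega$ let $H_\omega(j)=\sum_yp_y(j)$, the sum being over its children.

\begin{definition}[Pruning rule]\label{def:rule}
A trivial tree is left unchanged. Otherwise let $\omega_0$ be the root pattern. Sample its thinning $\omega_0,\dots,\omega_L$, and an independent uniform $\theta\in[3,4]$. Below, the rank of a child always means its original rank, and each child is pruned at most once, recursively and with fresh randomness.
\begin{itemize}
\item \emph{Stage $0$.} Prune the children $y$ with $H_{\omega_0}(\rk y)\le\theta$, in order of decreasing rank.
\item \emph{Stage $l\in\{1,\dots,L\}$.} The current pattern is $\omega_{l-1}$. Prune the children $y$ with $H_{\omega_l}(\rk y)\le\theta$ which are not yet pruned. Then prune the child which the thinning removes at this step, if necessary, and perform the deletion leading to $\omega_l$.
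\item Since $H_{\omega_L}\le3$, all remaining children are now trivial. Collapse the root.
\end{itemize}
\end{definition}

Lemmas~\ref{lem:rank} and~\ref{lem:thin} and Theorem~\ref{thm:prune} are proved in Section~\ref{sec:pf-prob}.

\section{Canonical paths and polynomial mixing}\label{sec:mix}

The three propositions below are proved in Section~\ref{sec:pf-paths}. Let $\mathsf O$ be the configuration of size $2$ made of two loops joined by an edge, with all faces coloured $+1$.

\begin{proposition}\label{prop:shrink}
For each $N$ and each configuration $X$ of size at most $N$, there is a random path $X=X_0,\dots,X_L=\mathsf O$ of $O(N^2)$ moves with $|X_j|\le|X_i|+C_0$ for all $i\le j$, where $C_0$ is universal. These paths satisfy, for every $Y$,
\[
\sum_{|X|\le N}\nu(X)\,\P(\text{the path of $X$ visits }Y)\le N^C\nu(Y).
\]
\end{proposition}

\begin{proposition}\label{prop:Z}
For all even $N\ge2$ we have $A_N\ge N^{-C}$.
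\end{proposition}

For $h=0$ and $q=1$, Proposition~\ref{prop:Z} also follows from the exact asymptotics in \cite{BBM,AMS}.

\begin{proposition}\label{prop:flow}
Let $N$ be even and large. Any two configurations $X,X'$ of size $N$ can be joined by a random path $\Gamma_{X,X'}$ of $N^{O(1)}$ flips and recolourings of faces of bounded degree, in such a way that for every $Y$,
\begin{equation}\label{eq:flow}
\sum_{X,X'}\nu(X)\nu(X')\,\P(Y\in\Gamma_{X,X'})\le N^C\nu(Y).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The flip graph on rooted triangulations is connected \cite[Appendix]{Bu}, so the chain is irreducible. We may therefore assume that $N=2n-4$ is large.

We first show that flips can move the root. Two adjacent edges of the cubic map which are neither loops nor parallel are dual to the two diagonals of a pentagon. Five alternate flips exchange them and restore the configuration. Two parallel edges can each be exchanged in this way with the third edge at a common vertex. A loop becomes a non-loop edge when its stick is flipped, so the root can be passed between a loop and its stick. The orientation of a non-loop root can be reversed by flipping it twice. Hence any rooting of $X'$ can be changed into any other by $O(N)$ flips, while staying within $O(1)$ flips of $X'$.

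For $X,X'\in\Omega_n$, follow $\Gamma_{X,X'}$ carrying the root along, then correct the root, and erase any cycles of the path. A configuration has between $1$ and $3N$ rootings. So $\pi_n=\nu/Z$ with $Z\ge A_N\ge N^{-C}$, and \eqref{eq:flow} gives
\[
\sum_{X,X'\in\Omega_n}\pi_n(X)\pi_n(X')\,\P(\text{the path visits }Y)\le N^C\pi_n(Y),\qquad Y\in\Omega_n .
\]
Each step of a path has transition probability $P(Y,Y')\ge c/N$. As in the multicommodity flow bound \cite{Si}, the Cauchy--Schwarz inequality along the paths yields, for every $f:\Omega_n\to\R$,
\[
\sum_{X,X'}\pi_n(X)\pi_n(X')(f(X)-f(X'))^2\le N^C\sum_{Y,Y'}\pi_n(Y)P(Y,Y')(f(Y)-f(Y'))^2 .
\]
This bounds the inverse spectral gap. For a lazy reversible chain, the mixing time is at most the inverse gap times $\log(4/\min\pi_n)$, up to rounding. Since $\min\pi_n\ge e^{-CN}$, the theorem follows.
\end{proof}

\section{Proofs of the combinatorial results}\label{sec:pf-comb}

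\subsection{Proofs for Section~\ref{sec:bij}: local moves and the closure}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
In a configuration of size at least $4$, any non-loop edge separating two distinct faces of the same colour can be erased.

(i) Give the inside of the loop the colour of the outside, and flip the stick. This creates a face of degree $2$. Erase the former loop.

(ii) By Euler's formula some face has degree at most $5$. Take an edge separating it from another face. If this edge is a loop, use (i). Otherwise give the small face the colour of the other one and erase the edge.

(iii) Give the inner faces of the blob the colour of the surrounding faces. As long as the blob contains a cycle other than a loop, erase an edge of it. What remains is a tree with loops at its ends. Remove lollipops until only one lollipop, or a plain edge, is left. Recolour the lollipop if needed.

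(iv) Insert an edge between the midpoints of the two edges, flip it, and erase it. The erasure is allowed because the result is connected, so the edge is not a bridge.
\end{proof}

For Proposition~\ref{prop:emul} we need the closure to be injective even when a few charge conditions fail. This is a form of the uniqueness of minimal orientations \cite{Be,AP}. We give a direct proof.

Let $\mathfrak m$ be a planar map with a root face and a marked vertex $v_*$. Let $\psi$ be an antisymmetric function from directed edges to $\{-1,0,1\}$. Its \emph{circulation} around a face is its sum along the boundary, with the face on the left. Let $\mathfrak g$ be a spanning tree. We call $(\mathfrak g,\psi)$ \emph{admissible} if
\begin{itemize}
\item $\psi(e)=-1$ for each edge $e\in\mathfrak g$ directed towards $v_*$;
\item $\psi(e)\le0$ for each edge $e\notin\mathfrak g$, directed so that the root face is on the right of its fundamental cycle.
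\end{itemize}

\begin{lemma}\label{lem:adm}
There is at most one admissible pair with given circulations. There is exactly one with all circulations zero.
\end{lemma}

\begin{proof}
Choose a real antisymmetric function $\alpha$ with circulation $1$ around every non-root face. Its sum along a directed simple cycle is positive if the root face is on the right, and negative otherwise. Give a directed edge $e$ the cost $(1+\psi(e),\alpha(e))$, and compare costs lexicographically.

Let $(\mathfrak g,\psi)$ be admissible, and let $D(v)$ be the cost of the path of $\mathfrak g$ from $v$ to $v_*$. Its first coordinate is $0$. Let $e=(v,v')$ be any directed edge other than a tree edge directed towards $v_*$. We claim that $\operatorname{cost}(e)+D(v')-D(v)>0$. The first coordinate is positive unless $\psi(e)=-1$. In that case $e\notin\mathfrak g$ and the root face is on the right of its fundamental cycle, so the second coordinate is positive. Thus the tree path is the unique cheapest path from $v$ to $v_*$.

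Two functions $\psi$ with the same circulations differ by a gradient. This changes the costs of all paths from $v$ to $v_*$ by the same amount. So the circulations determine $\mathfrak g$. They then determine $\psi$, since a gradient vanishing on a spanning tree is zero.

For existence, put $\psi(v,v')=d(v')-d(v)$, where $d$ is the distance to $v_*$. For each $v\ne v_*$, choose the first edge of a geodesic to $v_*$ which minimizes the sum of $\alpha$. These edges form a spanning tree $\mathfrak g$ whose paths are minimizers. If $e\notin\mathfrak g$ and $\psi(e)=-1$, minimality shows that $\alpha$ has a non-negative sum along the fundamental cycle of $e$. So the root face is on its right, which proves admissibility.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bij}]
Take a cluster of a marked configuration, and contract each interface bounding it to a point, together with everything beyond that interface. The result is the dual of the cluster viewed as a submap $\mathfrak m$ of the triangulation. The map $\mathfrak m$ has a marked vertex. Its root face is the one corresponding to the interface which leads towards the handle.

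Take the admissible pair with zero circulations, and cut the edges dual to $\mathfrak g$. A resulting stem is a leaf or a bud according as $\psi$ equals $1$ or $-1$ on the corresponding side of its face of $\mathfrak m$. The uncut edges form the dual spanning tree, rooted at the root face. By admissibility, on each of them $\psi$ takes a value $\delta\in\{0,1\}$ on the side of the parent and $-\delta$ on the side of the child. Call $\delta$ the charge of the child. The vanishing of the circulations is then exactly the charge condition at forks, on the outer sides of rings, and on their inner sides. The stick of the handle is dual to a loop, so it is uncut and has charge $0$. Doing this in every cluster gives the drawing of a tree of sort $(\pm1,0)$.

Along the contour of $\mathfrak g$ from $v_*$, each edge is seen first with $\psi=1$ and later with $\psi=-1$. So the closure restores the cut edges and the marks. Conversely, in the closure of any tree, the closing edges of a region are dual to a spanning tree of the cluster. Together with the charges, this tree forms an admissible pair with zero circulations. By uniqueness, the two constructions are inverse to each other.

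A region with $\ell$ leaves closes into $\ell+1$ faces. The handle contributes $tbq$, and the field terms of its inner face and of the marked face of the top region cancel. This gives \eqref{eq:weight}.
\end{proof}

\subsection{Proofs for Section~\ref{sec:prune}: from operations to moves}

\begin{proof}[Proof of Proposition~\ref{prop:emul}]
A \emph{perturbation} of a tree is obtained from its drawing by attaching at most two new stems at new vertices, placed on edges or on stems, and changing the status (bud or leaf) of $O(1)$ stems. We require that each region still has as many buds as leaves, so that the closure is defined.

Suppose that two consecutive stems of a region exchange their statuses. When they read ``$(\,)$'', they are matched to each other. When they read ``$)\,($'', they are matched to the two ends of the innermost pair which enclosed them, or still to each other if there was no such pair. The other pairs are unchanged. So the closure either stays the same, apart from its mark, or changes as in Lemma~\ref{lem:local}(iv).

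We now build a path from $\Phi(U)$ to $\Phi(U')$ which stays within $O(1)$ moves of closures of perturbations of $U$ or $U'$.

\emph{Deletion of an empty ring.} This is the removal of a lollipop.

\emph{Deletion of a leaf and a bud.} The drawing of $U$ is that of $U'$ with two extra stems. Slide the extra bud backwards along the contour of its region until it comes just after the extra leaf. Passing a vertex is a flip of the closure. To pass the tip of another stem, slide onto that stem, so that the two stems form the prongs of a fork. Then exchange the roles of the prongs, which at most exchanges two consecutive statuses, and slide down on the other side. At the end the two extra stems are matched to each other. Erasing their edge gives $\Phi(U')$. This takes $O(N)$ moves.

\emph{Collapse.} The collapsed subtree has bounded size, and the stems of its top region are consecutive along the contour. By $O(1)$ exchanges, arrange them as $(\,)\cdots(\,)$, followed by one more leaf if the charge is $1$. The closure is then $\Phi(U')$ with a bounded blob in place of the trivial subtree. Apply Lemma~\ref{lem:local}(iii).

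It remains to show that, for each $Y$, the trees of size at most $N$ having a perturbation with closure $Y$ have total weight at most $N^C\nu(Y)$. Summing this bound over configurations within $O(1)$ moves then gives the proposition.

Let $\Pi(Y)$ be the product of the numbers of faces of all clusters of $Y$. A perturbation with closure $Y$ defines an admissible pair in each cluster. The tree $\mathfrak g$ is dual to the closing edges, and $\psi$ is given there by the statuses. On the other edges $\psi$ is inherited from the unperturbed tree, with the value $0$ on any part of a stem which has become an inner edge. The circulations are bounded, and vanish on all but $O(1)$ faces.

Given $Y$, there are $O(N)$ choices for the face inside the handle, at most $\Pi(Y)$ for the marks, and $N^{O(1)}$ for the circulations. By Lemma~\ref{lem:adm} these data determine the perturbation, which comes from $N^{O(1)}$ trees. For each such tree $U$, the numbers of faces of each colour, of vertices of each kind, and of interfaces in $\Phi(U)$ and $Y$ differ by $O(1)$. Only $O(1)$ clusters change their number of faces. So \eqref{eq:weight} gives $w(U)\le N^C\nu(Y)/\Pi(Y)$, and the factors $\Pi(Y)$ cancel.
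\end{proof}

\section{Proofs of the probabilistic estimates}\label{sec:pf-prob}

\subsection{Finiteness at the radius of convergence}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
Let $t<t_c$, and let $Z_t(s,\delta)$ be the total $w_t$-weight of a sort. By \eqref{eq:weight}, $\sum_\tau(1+|\tau|)w_t(\tau)$ is finite for the sorts $(s,0)$. The same holds for $(s,1)$, since a tree of this sort and a bud can be placed on a fork.

Let $\rho$ be the left side of \eqref{eq:rho}, with $t$ and $Z_t$ in place of $t_c$ and $\bar Z$. Consider the rings of sort $(s,0)$ with an even number $m$ of letters, and omit the factor $1/(\ell+1)$ of the root. Their total weight is $tbqe^{-hs}\rho^m$ times the probability that a certain symmetric walk on $\mathbb Z^2$ is at the origin at time $m$. The coordinates of this walk are the charges of the two colours, and its steps have length at most $1$. Since the origin is the most likely position at even times, the probability is at least $(2m+1)^{-2}$.

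By Jensen's inequality, restoring the omitted factor divides the weight by at most a linear function of $m$, because the children have finite mean size. As $Z_t(s,0)<\infty$, we get $\rho\le1$. Letting $t\uparrow t_c$ proves \eqref{eq:rho}.

Finally, attach a handle to each configuration and sum \eqref{eq:weight} over the marks. This gives $\sum_kA_k\le C(\bar Z(1,0)+\bar Z(-1,0))$.
\end{proof}

\subsection{Ranks}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Exposures increase when the upper node is moved towards the root. So a tree with a subtree in $E_j$ is itself in $E_j$. If $\tau\in E_{j+1}$ is witnessed by an index $i<j$, the same witness shows $\tau\in E_j$. If it is witnessed by $i=j$, then $\tau$ has a subtree in $E_j$. Thus $E_{j+1}\subset E_j$. Operations preserve the types of the surviving subtrees and can only decrease exposures. By induction on $j$, they cannot move a tree into $E_j$ from outside.

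Call a subtree \emph{$j$-minimal} if it is in $E_j$ and none of its children is. Let $D_j$ be the number of these subtrees, which are disjoint. By \eqref{eq:basic}, $\E D_0\le CN$.

Fix $i<j$ and put $Q=K^{j-i}$. Call an $i$-minimal subtree $v$ \emph{unlucky} if its $i$-exposure to some ancestor is at least $Q$, and fewer than $Q/2$ of the side subtrees up to the first such ancestor are in $E_i$. Fix a position in the tree, and condition on the patterns of its ancestors and on the subtree at this position. The side subtrees are then independent. The number of them in $E_i$, up to that first ancestor, is a sum of independent Bernoulli variables with mean at least $Q$. By Chebyshev's inequality it is below $Q/2$ with probability at most $4/Q$. So the expected number of unlucky subtrees is at most $4\E D_i/Q$.

Each $j$-minimal subtree $x$ contains, for some $i<j$, a subtree $v\in E_i$ whose $i$-exposure to $x$ is at least $K^{j-i}$. By moving $v$ down we may take it $i$-minimal. Either $v$ is unlucky, or $x$ contains at least $K^{j-i}/2$ subtrees which are $i$-minimal. Since the subtrees $x$ are disjoint,
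\[
\E D_j\le\sum_{i<j}6K^{i-j}\,\E D_i .
\]
As $6\sum_{d\ge1}(2/K)^d=1$, induction gives $\P(E_j)\le\E D_j\le CN2^{-j}$.

If $|\tau|\le N$ and $\tau\in E_j$ with $j\ge1$, then $K^{j-i}\le2N\cdot CN2^{-i}$ for some $i<j$. Hence $2^j\le CN^2$.
\end{proof}

\subsection{Thinning}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Fix the type $(s,\delta,u)$ and the label $u'$ of the ring. With $t=t_ce^{-1/N}$, put
\[
z_1=tb\sqrt{Z(s,1,u)},\quad z_2=tbZ(s,0,u),\quad z_3=tb\sqrt{Z(-s,1,u')},\quad z_4=tbZ(-s,0,u'),
\]
and $\eps=1-2z_1-z_2-2z_3-z_4$. Let $\bar z_i\ge z_i$ be the same quantities computed with $t_c$ and $\bar Z$. By \eqref{eq:rho}, $\eps\ge\bar z_i-z_i$. So there is $\kappa>0$, depending only on $(\beta,h,q)$, with
\begin{equation}\label{eq:kappa}
\eps\ge0,\qquad\max(\eps,z_i)\ge\kappa\quad(1\le i\le4).
\end{equation}

The \emph{counts} of a pattern are $x=(x_1,\dots,x_4)$. Here $x_1,x_3$ are the numbers of buds of colours $s,-s$, and $x_2,x_4$ are the numbers of children of charge $0$ and colours $s,-s$. The four classes have $x_1+\delta,x_2,x_3,x_4$ children, and $m=2x_1+\delta+x_2+2x_3+x_4$. Given its counts, the pattern is uniform. Up to a common factor, the probability of the counts $x$ of a non-empty pattern is
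\[
F(x)=\frac{m!\;z_1^{2x_1}z_2^{x_2}z_3^{2x_3}z_4^{x_4}}{x_1!\,(x_1+\delta)!\,x_2!\,x_3!^2\,x_4!}.
\]

\emph{Construction.} The product formula for Bessel functions \cite[\S10.21(iii)]{DLMF} gives summable positive numbers $\rho_{\delta,k}$ with
\[
f_\delta(y):=\sum_{k\ge0}\frac{y^{2k}}{k!\,(k+\delta)!}=\prod_{k\ge1}(1+\rho_{\delta,k}y^2).
\]
Let $\xi(\lambda)=(\xi_1,\dots,\xi_4)(\lambda)$, $\lambda\ge0$, have four independent coordinates. The coordinates $\xi_2,\xi_4$ are Poisson processes of rates $z_2,z_4$. The coordinate $\xi_1(\lambda)$ counts the indices $k$ with $T_k\le\lambda$, where the $T_k$ are independent and
\[
\P(T_k\le\lambda)=\varpi_k(\lambda):=\frac{\rho_{\delta,k}z_1^2\lambda^2}{1+\rho_{\delta,k}z_1^2\lambda^2}.
\]
Define $\xi_3$ in the same way from $\rho_{0,k}$ and $z_3$. Setting
\[
g(\lambda)=e^{-\lambda}\lambda^\delta f_\delta(z_1\lambda)\,e^{z_2\lambda}f_0(z_3\lambda)\,e^{z_4\lambda},
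\]
we have
\begin{equation}\label{eq:gamma}
g(\lambda)\,\P(\xi(\lambda)=x)=F(x)\,\frac{\lambda^me^{-\lambda}}{m!}.
\end{equation}
So under the measure $g(\Lambda)d\Lambda\otimes\P(d\xi)$, the event $\xi(\Lambda)=x$ has mass $F(x)$.

Given the counts $x^0$ of $\omega_0$, sample $(\Lambda,\xi)$ from this measure conditioned on $\xi(\Lambda)=x^0$, and read the jumps of $\xi$ backwards from time $\Lambda$. At each jump remove a uniform child of the corresponding class, and a uniform bud of its colour if it has charge $1$. Given the history of the counts, the current pattern remains uniform.

\emph{Three estimates.} First, put $y=z_1\lambda$ and $\mu=\E\xi_1(\lambda)=yf_\delta'(y)/(2f_\delta(y))$. We have $\E[\xi_1(\xi_1+\delta)]=y^2$ and $\operatorname{Var}\xi_1\le\mu$, so $y-1\le\mu\le y$. The same holds for $\xi_3$. In particular $f_\delta'\le2f_\delta$, and
\begin{equation}\label{eq:g}
g(\Lambda)\le g(\lambda)\,\frac\Lambda\lambda\,e^{-\eps(\Lambda-\lambda)}\qquad(\Lambda\ge\lambda).
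\end{equation}

Second, the density of the event that $\xi$ enters $x$ at time $\lambda$ through a jump of coordinate $i'$ is at most
\begin{equation}\label{eq:jump}
\frac{2x_{i'}}\lambda\,\P(\xi(\lambda)=x).
\end{equation}
This is immediate for the Poisson coordinates. For the others it follows from $\varpi_k'\le2\varpi_k/\lambda$.

Third, let $\Lambda\ge2\lambda$ and condition on the history up to time $\lambda$, including the $T_k$ which have occurred. We have $\P(T_k\le\Lambda\mid T_k>\lambda)\ge\frac34\varpi_k(\Lambda)$. So for each $i$, the increment $\xi_i(\Lambda)-\xi_i(\lambda)$ is Poisson or a sum of independent Bernoulli variables, with mean at least $(z_i\Lambda-1)/2$. Markov's inequality for $e^{-\xi_i(\Lambda)}$ gives
\begin{equation}\label{eq:tail}
\P(\xi_i(\Lambda)\le M\mid\text{history})\le e^{M+1-z_i\Lambda/4}.
\end{equation}

\emph{Conclusion.} For $\Lambda\ge2\lambda+8(M+1)/\kappa$, the product of $e^{-\eps(\Lambda-\lambda)}$ and the probability in \eqref{eq:tail} is at most $e^{-\kappa\Lambda/8}$, by \eqref{eq:kappa}. With \eqref{eq:g} we obtain
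\[
\int_\lambda^\infty g(\Lambda)\,\P(\xi_i(\Lambda)\le M\mid\text{history})\,d\Lambda\le C\,g(\lambda)\frac{(\lambda+M)^2}{\lambda}.
\]
Consider the event that $\xi_i(\Lambda)\le M$, and that the backward reading visits $x$ and next decreases coordinate $i'$. By \eqref{eq:jump} and \eqref{eq:gamma}, and since $m\ge4$, its mass is at most
\[
Cx_{i'}F(x)\int_0^\infty\Big(1+\frac M\lambda\Big)^2\frac{\lambda^me^{-\lambda}}{m!}\,d\lambda\le Cx_{i'}F(x)\Big(1+\frac Mm\Big)^2 .
\]
On this event the pattern is uniform given its counts $x$, and the removed child is uniform among at least $x_{i'}$ children. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:prune}}

To prune an unlabelled tree, sample its labels from their conditional law and apply Definition~\ref{def:rule}. By \eqref{eq:compare}, it suffices to prove that for each labelled tree $U$,
\begin{equation}\label{eq:goal}
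\P(|\tau|\le N,\text{ the pruning of $\tau$ visits }U)\le N^C\,\P(\tau=U).
\end{equation}
For trivial $U$ this follows from \eqref{eq:basic}. Otherwise we may assume $|U|\le N$ and, at the cost of a factor $N$, fix the node $v$ of $U$ at which the next operation takes place.

Let $v_0,\dots,v_d=v$ be the line from the root to $v$. Let $U_k$ be the subtree of $U$ at $v_k$, and let $r_k=\rk(U_k)$. For a random tree $\tau$ of the type of $U_k$, set
\[
L_k(j)=\frac{\P(|\tau|\le N,\ \rk\tau=j,\text{ the pruning visits $U_k$ and next operates at }v)}{\P(\tau=U_k)},
\]
and put $\mathcal L_k=\sum_jR^{-j}L_k(j)$ with $R=2K^2$. By Lemma~\ref{lem:rank}, $L_k(j)=0$ unless $r_k\le j\le J$, where $J=2\log_2N+C$.

We use one observation repeatedly. Suppose that a child $y$ is known to be either untouched, or completely pruned and of original rank at least $j$. By \eqref{eq:basic}, the probability that this is compatible with a prescribed current value $T$ is at most
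\begin{equation}\label{eq:sib}
\P(y=T)+p_y(j)\1_{T\text{ trivial}}\le\P(y=T)\,e^{p_y(j)/\eta}.
\end{equation}
Given the root pattern, its thinning and $\theta$, the children and their prunings are independent, so these bounds multiply.

During a stage $l\ge1$, let $j_*$ be the least $j$ with $H_{\omega_l}(j)\le\theta$. It depends only on the thinning and $\theta$. Every child pruned because of its rank, at this stage or earlier, has rank at least $j_*$. Moreover $H_{\omega_{l-1}}(j_*)\le5$. So at such a stage the exponential factors in \eqref{eq:sib} have product at most $e^{5/\eta}$.

\medskip\noindent\emph{Step 1: the bottom of the line.} Let $\omega$ be the root pattern of $U_d$. The probability that $\omega_0$ has at most $N$ letters and its thinning visits $\omega$ is at most $N^C\P(\omega_0=\omega)$. If $\omega$ has more than three children, this follows from Lemma~\ref{lem:thin}. Otherwise either $\omega_0=\omega$, or $\omega$ is preceded by one of $O(1)$ patterns with four children. Each of these is at most as likely as $\omega$, because $z_i\le1$, and Lemma~\ref{lem:thin} applies to it.

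The children contribute a factor at most $\eta^{-3}$ before a collapse, and at most $\eta^{-1}e^{5/\eta}$ before a deletion. Hence
\begin{equation}\label{eq:base}
\mathcal L_d\le N^C .
\end{equation}

\medskip\noindent\emph{Step 2: one node of the line.} Let $k<d$, let $\omega$ be the root pattern of $U_k$, and let $m$ be its number of letters. Let $y$ be its child in position $v_{k+1}$, and put
\[
G_k(j)=H_\omega(j)-p_y(j).
\]
On the event defining $L_k$, the current pattern is $\omega$ and the child $y$ is being pruned. Its pruning is at $U_{k+1}$, and its siblings have the values they have in $U_k$. We bound the contribution to $\mathcal L_k$ of the case where $y$ had original rank $j$.

\emph{Suppose that $y$ is pruned at stage $0$.} Then $\omega_0=\omega$ and $G_k(j)\le4$. The siblings pruned before $y$ had rank at least $j$, and $\rk\tau\ge j$. By \eqref{eq:sib} the contribution is at most
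\begin{equation}\label{eq:c0}
R^{-j}L_{k+1}(j)\exp\big(\min(G_k(j),4)/\eta\big).
\end{equation}

\emph{Suppose that $y$ is pruned at a stage $l\ge1$}, so that $\omega_{l-1}=\omega$. As $y$ was not pruned earlier, $H_\omega(j)>\theta\ge3$. So $G_k(j)\ge2$, and there is a class $i$, depending only on $\omega$ and $j$, whose members $y'$ have $p_{y'}(j)\ge3/(4m)$. Let $j'=\rk\tau\ge j$. Since $\tau\notin E_{j'+1}$, the $j$-exposure of $y$ in the original tree is less than $K^{j'+1-j}$. Therefore $\omega_0$ has at most
\[
M=2mK^{j'+1-j}
\]
children of class $i$.

Let $y'$ be the child which the thinning removes from $\omega$. Either $y'=y$, or
\[
H_\omega(j)-p_{y'}(j)\le\theta<H_\omega(j).
\]
The second case requires $H_\omega(j)\le5$, and has conditional probability at most $p_{y'}(j)$ given the thinning. We sum Lemma~\ref{lem:thin} over $y'$, using $\sum_{y'}p_{y'}(j)\le5$ in the second case. The probability that the thinning and $\theta$ meet all these requirements is at most
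\[
C(1+M/m)^2\,\P(\omega_0=\omega)\le CK^{2(j'-j)}\,\P(\omega_0=\omega).
\]
The siblings of $y$ contribute at most $e^{5/\eta}$. Indeed, a child $y'\neq y$ which is not pruned because of its rank is pruned after $y$. Multiplying by $R^{-j'}$ and summing over $j'\ge j$, we get a contribution at most
\begin{equation}\label{eq:c1}
C\,R^{-j}L_{k+1}(j)\,\1_{G_k(j)\ge2}.
\end{equation}

The sum of \eqref{eq:c0} and \eqref{eq:c1} is at most $R^{-j}L_{k+1}(j)\exp(C\min(G_k(j),1))$. Only $j\ge r_{k+1}$ contributes, and $G_k$ is non-increasing. Thus
\begin{equation}\label{eq:rec}
\mathcal L_k\le\mathcal L_{k+1}\exp\big(C\min(G_k(r_{k+1}),1)\big).
\end{equation}

\medskip\noindent\emph{Step 3: the whole line.} We have $J\ge r_0\ge\dots\ge r_d$. For a given $r$, the indices $k$ with $r_{k+1}=r$ form an interval $[k_1,k_2]$, if there are any. The $r$-exposure from $v_{k_2+1}$ to $v_{k_1+1}$ equals $\sum_{k=k_1+1}^{k_2}G_k(r)$. It is less than $K$, since otherwise $U_{k_1+1}$ would be in $E_{r+1}$. Therefore
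\[
\sum_{k<d}\min(G_k(r_{k+1}),1)\le(K+1)(J+1).
\]
With \eqref{eq:base} and \eqref{eq:rec} this gives $\sum_jL_0(j)\le R^J\mathcal L_0\le N^C$, which proves \eqref{eq:goal}.\qed

\section{Proofs of the results on canonical paths}\label{sec:pf-paths}

\subsection{Shrinking a configuration}

\begin{proof}[Proof of Proposition~\ref{prop:shrink}]
Attach a handle to $X$ at an arbitrary place, by reversing Lemma~\ref{lem:local}(i), and choose the marks uniformly. This gives a tree $\tau$ of size $|X|+1$, which determines $X$. By \eqref{eq:weight}, $\nu(X)$ times the probability of obtaining $\tau$ is at most $Cw(\tau)$.

Prune $\tau$ by Theorem~\ref{thm:prune}, applied with $N+1$, and replace each operation by the path of Proposition~\ref{prop:emul}. The closure of a trivial tree becomes $\mathsf O$ after recolouring. The bounds on the length and on the sizes follow, since there are $O(N)$ operations and none increases the size.

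The middle parts of the paths put a load at most $N^C\sum_{U\in\mathcal U(Y)}w(U)\le N^C\nu(Y)$ on $Y$. The initial parts stay within $O(1)$ moves of $X$. The final parts visit only configurations of size $2$, with total load at most $\sum_kA_k\le C$.
\end{proof}

\subsection{The lower bound on the partition function}

We use the Hobby--Rice theorem \cite{HR}. Given three integrable real functions on an interval, one can cut the interval at three points at most and divide the pieces into two families, so that each function has the same integral over both families.

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
Let $B_k$ be the total $w$-weight of the trees of size $k$, of all four sorts. Use \eqref{eq:weight}, placing trees of charge $1$ on a fork with a bud. This gives
\begin{equation}\label{eq:AB}
A_k\le CB_{k+1},\qquad B_k\le Ck^2(A_{k+1}+A_{k+2}).
\end{equation}
In particular $\sum_kB_kz^k$ has radius of convergence $1$. We claim that there is $C_1$ such that, for large $k$,
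\begin{equation}\label{eq:split}
B_k\le k^{C_1}\max\big\{B_lB_{l'}:\ l,l'\in[k/20,19k/20],\ l+l'\ge k\big\}.
\end{equation}

Let $|\tau|=k$. If some subtree has size in $[k/10,9k/10]$, cut it off and put a trivial tree in its place. This produces two trees.

Otherwise take a minimal subtree of size greater than $9k/10$. Its children have size less than $k/10$, so it is a ring. Represent its letters by consecutive unit intervals. Apply the Hobby--Rice theorem to the number of vertices contributed by a letter and to its charges in the two colours. Assign the at most three cut letters arbitrarily. Each family then has bounded charges, and contributes between $0.15k-O(1)$ and $0.8k+O(1)$ vertices. Leave the first family in place, and make the second one the word of a new ring. Append $O(1)$ buds and leaves to both rings to restore the charge conditions. Again we have two trees.

In both cases the sizes are as in \eqref{eq:split}, and a given pair of trees arises from $k^{O(1)}$ trees $\tau$. Only $O(1)$ factors of Table~\ref{tab} are created or changed, each by a factor at most $Ck$. This proves \eqref{eq:split}.

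Put $\widetilde B_k=(400k)^{C_1}B_k$. Then \eqref{eq:split} gives $\widetilde B_k\le\max\widetilde B_l\widetilde B_{l'}$ over the same pairs. Let $N$ be large, and suppose that $\widetilde B_k<1$ for all $k\in[N,20N]$. Then $\widetilde B_k\le e^{-\zeta k}$ on this range for some $\zeta>0$, and by induction for all $k\ge N$. This contradicts the value of the radius of convergence. By \eqref{eq:AB}, there is therefore $k\in[N,20N+2]$ with $A_k\ge N^{-C}$.

Every path of moves from size $k$ to size $2$ visits size $N$. Summing the bound of Proposition~\ref{prop:shrink} over $|Y|=N$ gives $A_k\le k^CA_N$. The result follows for large $N$, and then for all even $N$ by increasing $C$.
\end{proof}

\subsection{Paths at fixed size}\label{sec:pf-flow}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
We first build paths of moves whose sizes stay in $[N-O(1),N]$, and then bring the size back to $N$.

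\medskip\noindent\emph{Step 1: joining two configurations.} Draw $Y$ and $Y'$ on opposite sides of a circle. Connect each of them to the circle by a new edge, starting from a new vertex on one of its edges, which we call its \emph{foot}. All faces inherit colours. We call the result a \emph{junction} of $Y$ and $Y'$. It has size $|Y|+|Y'|+4$, and its weight is comparable to $\nu(Y)\nu(Y')$. A configuration of size at most $N$ is a junction in $N^{O(1)}$ ways.

A foot can slide around its face. It can also cross the edge on which it stands, as follows. Insert an edge which starts just before the foot, passes around the circle, and ends just after the foot. The face created next to the circle has bounded degree. Give it the colour of the face across the original edge, and erase one of the two edges separating these faces.

So any two junctions of $Y$ and $Y'$ are connected by $O(N)$ moves, during which the size exceeds that of a junction by at most $2$. A move of $Y$ or $Y'$ can be performed on a junction whose feet avoid the edge being flipped or erased. The degree of a recoloured face increases by at most $6$.

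\medskip\noindent\emph{Step 2: shrinking one side while growing the other.} Fix an even $\Delta\ge2C_0+8$. By Lemma~\ref{lem:local}(ii), reduce $X$ and $X'$ to configurations $\widetilde X$ and $\widetilde X'$ of size $N-\Delta$. By reversing Lemma~\ref{lem:local}(i) and (iii), we can pass from $\widetilde X$ to a junction of $\widetilde X$ and $\mathsf O$ in $O(1)$ moves, and likewise for $\widetilde X'$.

Let $(Y_i)$ be the path of Proposition~\ref{prop:shrink} from $\widetilde X$ to $\mathsf O$. Let $(Y'_j)$ be an independent such path for $\widetilde X'$, run backwards. Put $N_1=N-\Delta+C_0+2$. From $(i,j)$, advance the second path if it is unfinished and $|Y_i|+|Y'_{j+1}|\le N_1$. Otherwise advance the first. Once the first path is finished the second can always advance, so both are completed.

Consider the total size $|Y_i|+|Y'_j|$. At the start, and after each step of the second path, it is at most $N_1$. A run of steps of the first path raises it by at most $C_0$. At the start, and after each step of the first path, it is at least $N-\Delta-2$. A run of steps of the second path lowers it by at most $C_0$. Since $N_1+C_0+6\le N$, Step 1 turns this sequence into a path of $O(N^3)$ moves from $X$ to $X'$, with sizes in $[N-O(1),N]$.

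This path satisfies \eqref{eq:flow}. Its two ends stay within $O(1)$ moves of $X$ or $X'$, and so put a load at most $N^CA_N\nu(Y)\le N^C\nu(Y)$ on $Y$. Every other configuration on it is within $O(1)$ moves of a junction of some $Y_i$ and $Y'_j$. By independence and Proposition~\ref{prop:shrink}, for any configurations $V,V'$,
\[
\sum_{X,X'}\nu(X)\nu(X')\,\P\big(V\in(Y_i),\ V'\in(Y'_j)\big)\le N^C\nu(V)\nu(V').
\]
For a given $Y$ there are $N^{O(1)}$ relevant pairs $(V,V')$, and each has $\nu(V)\nu(V')\le C\nu(Y)$.

\medskip\noindent\emph{Step 3: restoring the size.} Call \emph{extension} of $V$ any configuration obtained from $V$ by one insertion. Any two extensions of $V$ are connected, through extensions of $V$, by $O(|V|)$ flips and recolourings of faces of degree $2$. To see this, slide one end of the inserted edge until it is next to the other, which creates a digon. By sliding both ends, carry the digon to any edge of the current face. To enter the neighbouring face, give the digon the colour of that face, and regard its other edge as the inserted one. Following a sequence of distinct faces takes $O(|V|)$ steps in total.

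Let $|Y|=N-2r$ with $r=O(1)$. A \emph{padding} of $Y$ is obtained by placing $r$ digons of arbitrary colours along its edges, in series if they share an edge. It has size $N$. By moving the digons one at a time, we can connect any two paddings of $Y$ by $O(N)$ flips and recolourings.

Now let $Y\to Y'$ be a move of the path of Step 2. If it is a flip or a recolouring, perform it on a padding whose digons avoid the flipped edge. Degrees increase by $O(1)$. If it is an insertion, then $r\ge1$. Let $V$ be $Y$ with $r-1$ digons. Some padding of $Y$ and some padding of $Y'$ are both extensions of $V$, so they are connected as above. Erasures are treated by reversing this.

We obtain a path of $N^{O(1)}$ flips and bounded-degree recolourings, all at size $N$. Each of its configurations is within $O(1)$ moves of the path of Step 2. So \eqref{eq:flow} still holds, with a larger constant.
\end{proof}

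\end{document}
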